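\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\M}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\bV}{\mathbb V}
\newcommand{\bE}{\mathbb E}
\newcommand{\fg}{\mathfrak g}
\newcommand{\ep}{\varepsilon}
\newcommand{\cs}{\operatorname{cs}}
\newcommand{\ks}{\operatorname{ks}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\av}{\operatorname{av}}
\newcommand{\Sp}{\operatorname{Sp}}

\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
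\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title[Instantons and hyperbolic $4$-manifolds]{Instantons, conformal ends, and the Kirby--Siebenmann invariant of hyperbolic $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that the Casson--Sullivan invariant of a homeomorphism from a smooth $4$-manifold to a closed oriented hyperbolic $4$-manifold vanishes on every closed oriented immersed hypersurface that is totally geodesic or locally convex. For an infinite family of hyperbolic $4$-manifolds with large first Betti number, it follows that all smooth structures are concordant. The proof extends Rohlin's theorem to certain topological $4$-manifolds that carry an anti-self-duality equation but no evident Dirac operator.
\end{abstract}
\maketitle

\section{Introduction}

We use instantons to rule out smooth structures on hyperbolic $4$-manifolds that the high dimensional theory would predict. A homeomorphism $h: X\to M$ of closed smooth $4$-manifolds gives $M\times[0,1]$ a smooth structure near its boundary. The only obstruction to extending it is a Kirby--Siebenmann class
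\[
\cs(h)\in H^3(M;\Z/2),
\]
known as the Casson--Sullivan invariant \cite{KS,FQ}. The same group classifies the smoothings of $M\times\R$ up to concordance. To ask which classes have the form $\cs(h)$ is therefore to ask which of these smoothings come from dimension four.

For $M=S^1\times S^3$, the class $\cs(h)$ is the Rohlin invariant of $X$. Mrowka, Ruberman and Saveliev \cite{MRS} lifted it to an integer $\lambda_{\rm SW}(X)$. They conjectured that this integer agrees up to sign with the Furuta--Ohta count \cite{FO} of flat connections, which would force $\cs(h)=0$. Both counts use zero dimensional moduli spaces, and these are available because the Euler characteristic and signature vanish. A hyperbolic $4$-manifold has positive Euler characteristic, and $b^+$ grows linearly in its finite covers. Nevertheless we prove a vanishing theorem in that setting.

Call a closed oriented hypersurface, immersed in an oriented hyperbolic manifold, \emph{almost convex} if its principal curvatures with respect to one of the two unit normals are all greater than $-1$. Our convention is that a round sphere has positive curvatures with respect to its outward normal. Totally geodesic and locally convex hypersurfaces are almost convex.

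\begin{thm}\label{T:A}
Let $M$ be a closed oriented hyperbolic $4$-manifold, $X$ a smooth manifold, and $h:X\to M$ a homeomorphism. Then
\[
\langle\cs(h),[Y]\rangle=0
\]
for every almost convex hypersurface $Y$ in $M$.
\end{thm}

Sometimes these hypersurfaces carry all of the third homology. Let $\cP\subset\mathbb H^4$ be a compact right-angled polytope with $m$ facets. There are infinitely many of these, obtained for instance by repeatedly doubling the right-angled $120$-cell. Let $M_\cP$ be the quotient of $\mathbb H^4$ by the commutator subgroup of the reflection group of $\cP$. It is a closed oriented hyperbolic manifold with $b_1>0$, tiled by $2^m$ copies of $\cP$.

\begin{thm}\label{T:B}
Every homeomorphism from a smooth manifold $X$ to $M_\cP$ has vanishing Casson--Sullivan invariant. In particular, $X$ is smoothly $s$-cobordant to $M_\cP$, and no non-standard concordance class of smoothings of $M_\cP\times\R$ contains a product.
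\end{thm}

By contrast, in dimensions five and higher every class in $H^3(M;\Z/2)$ is realized by a PL structure. Ontaneda \cite{On} used totally geodesic submanifolds to realize non-zero classes on hyperbolic $6$-manifolds by negatively curved manifolds. On oriented $4$-manifolds, all classes are realized after a connected sum with $S^2\times S^2$; see Scharlemann \cite{Sch} and Galvin \cite{Ga}. Exotic smooth structures on other closed aspherical $4$-manifolds were found in \cite{DHHRS}.

The idea of the proof is as follows. An almost convex hypersurface bounds an immersed hyperbolic funnel, which can be compactified conformally. We give the funnel the smooth structure pulled back from $X$, and attach a standard collar along its boundary at infinity $\Lambda$. Closing up produces a topological spin manifold $Z$, smooth away from $\Lambda$, whose signature is $8\langle\cs(h),[Y]\rangle$ modulo $16$. We say that such a manifold is \emph{modeled on} $h$; the precise definition is in Section~\ref{S:ends}. Most of the paper is devoted to the following result.

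\begin{thm}\label{T:C}
Let $Z$ be a closed simply connected topological spin $4$-manifold modeled on a homeomorphism $h$. Then $\sign(Z)$ is divisible by $16$.
\end{thm}

We construct a moduli space of concentrated instantons on $Z$. Fixing their size cuts out a \emph{smooth} spin $4$-manifold $N$ with a map of odd degree to $Z$. An index formula expresses $\sign(N)$ in terms of $\sign(Z)$ and one further characteristic number. Instantons with gauge group $\Sp(2)$ show that this number is zero, and we then apply Rohlin's theorem to $N$.

The argument treats all the manifolds $(\mathbb H^k/\Gamma)\times S^{4-k}$ at once. The case $k=1$ gives the vanishing for $S^1\times S^3$ predicted in \cite{MRS}. We do not address the conjectured equality of integers there. Nor do we prove that $\cs(h)=0$ for every hyperbolic $4$-manifold: our method says nothing about homology classes outside the span of the almost convex hypersurfaces.

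Several ingredients come from earlier work. Gauge theory on periodic ends is due to Taubes \cite{T2}. Our function spaces, and the use of integrability just above $L^2$, follow the quasiconformal gauge theory of Donaldson and Sullivan \cite{DS}. Their results do not apply here, because $h$ need not be quasiconformal. We replace their charts by bounded homotopy equivalences, in the spirit of Hilsum and Skandalis \cite{HS}. Solving the equation modulo an obstruction space is a device of Taubes \cite{T1}, and the degree of $N$ is found by a variant of Donaldson's argument \cite{Do}. Extracting a relation from a larger moduli space by localization follows Pidstrigach and Tyurin \cite{PT}. For a different recent application of $\lambda_{\rm SW}$ to the Rohlin invariant, see \cite{RS}.

The paper is organized as follows. Section~\ref{S:ends} develops calculus on $Z$. Section~\ref{S:operator} contains the basic regularity estimate and the index formula. Section~\ref{S:moduli} defines the moduli spaces and proves compactness. Section~\ref{S:link} constructs $N$ and proves Theorem~\ref{T:C}. Theorem~\ref{T:A} is deduced in Section~\ref{S:cs}, and Section~\ref{S:examples} gives examples, including Theorem~\ref{T:B}.

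\section{Manifolds with conformal ends}\label{S:ends}

\subsection{Definition}
Let $h:X\to M$ be an orientation preserving homeomorphism of closed oriented Riemannian $4$-manifolds, not necessarily connected. Let $(U,g_U)$ be an oriented Riemannian $4$-manifold that is a tubular neighborhood of a closed submanifold $\Lambda$ of positive codimension, and let $t$ be the distance to $\Lambda$. A \emph{conformal end over} $M$ is an orientation preserving local isometry
\[
\varpi:(U-\Lambda,\ t^{-2}g_U)\longrightarrow M.
\]
A closed oriented topological $4$-manifold $Z$ is \emph{modeled on} $h$ if it contains such a $U$ as an open subset, and $V=Z-\Lambda$ has a smooth structure for which $h^{-1}\varpi$ is a local diffeomorphism near $\Lambda$. Until Section~\ref{S:cs}, we assume that $Z$ is simply connected.

Give $V$ a metric that is pulled back from $X$ near $\Lambda$, and extend $t$ to a positive continuous function on $V$. Near $\Lambda$, both this metric and $t^{-2}g_U$ are complete and have bounded geometry.

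Choose smooth maps close to $h$ and $h^{-1}$. Near $\Lambda$, they lift to smooth maps
\[
f:V\to U-\Lambda\qquad\text{and}\qquad f':U-\Lambda\to V
\]
of degree one. These move points by at most $t/10$ in the metric $g_U$, and all their derivatives are bounded in the complete metrics. The composites $f'f$ and $ff'$ are homotopic to the identity along short geodesics. Integration along the homotopies gives
\begin{equation}\label{E:homotopy}
1-f^*f'^*=dH+Hd\qquad\text{and}\qquad 1-f'^*f^*=dH'+H'd.
\end{equation}

\subsection{Differential forms}
For a $k$-form $\alpha$ on $V$, let $[\alpha](x)$ be its $C^{0,1/2}$ norm on the unit ball about $x$. Define $\cL^r$ by the norm
\[
\|\alpha\|_r=\Big(\int_V\big(t^{-k}[\alpha]\big)^r\,t^4\,d{\rm vol}\Big)^{1/r},
\]
and define $t\cL^r$ by inserting one more factor of $t^{-1}$ in front of $[\alpha]$. The same definitions apply on $U-\Lambda$ with the metric $t^{-2}g_U$. There, $\|\alpha\|_r$ dominates the ordinary $L^r$ norm for $g_U$.

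The measure $t^4\,d{\rm vol}$ is finite. On replacing the integral by a sum over a net of unit balls, one sees the following.
\begin{itemize}
\item The maps $f^*$ and $f'^*$ preserve $\cL^r$, and $H$ and $H'$ take $\cL^r$ to $t\cL^r$.
\item If $r<4$ then $t\cL^r\subset\cL^{r^*}$, where $r^*=4r/(4-r)$. If $r>4$ then functions in $t\cL^r$ are $O(t^{1-4/r})$.
\item A set that is bounded in $\cL^{r'}$ for some $r'>r$, and bounded in $C^1$ on compact subsets of $V$, is precompact in $\cL^r$.
\end{itemize}

Call a form $\alpha$ on $V$ \emph{admissible} if $\alpha$ and $d\alpha$ are in $\cL^1$, and the identity $d(f'^*\alpha)=f'^*d\alpha$ holds across $\Lambda$ in the sense of distributions on $U$. Since $f'^*$ is multiplicative, a product of admissible forms is admissible whenever H\"older's inequality controls all terms in the Leibniz rule.

\begin{lemma}\label{L:stokes}
{\rm(a)} If $\theta\in t\cL^1$ and $d\theta\in\cL^1$, then $\theta$ and $d\theta$ are admissible.

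{\rm(b)} If a form $\beta$ on $U$ and its distributional derivative are in $\cL^1$, then $f^*\beta$ is admissible.

{\rm(c)} If $\alpha$ is an admissible $3$-form, then $\int_V d\alpha=0$.
\end{lemma}

\begin{proof}
Let $\chi_\ep$ vanish for $t<\ep$ and equal one for $t>2\ep$. Then $d\chi_\ep\wedge\theta\to0$ in $\cL^1$, on either side. This proves (a), and also (c) for forms in $t\cL^1$. Statement (b) follows by applying the same observation to $H'\beta$ and $H'd\beta$ in \eqref{E:homotopy}. For (c), we may assume that $\alpha$ is supported near $\Lambda$. Then $d\alpha=f^*f'^*d\alpha+dHd\alpha$. The second term integrates to zero, and the first integrates to $\int_U d(f'^*\alpha)=0$ because $f$ has degree one.
\end{proof}

Let $\cE^*$ be the algebra of smooth forms on $V$ that, near $\Lambda$, are pull-backs by $f$ of smooth forms on $U$. At a point of $\Lambda$, its stalk is that of the de Rham complex of $U$. Hence it is a fine resolution of the constant sheaf on $Z$, and it computes the ring $H^*(Z;\R)$.

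Fix $2<p<4$, to be restricted in Section~\ref{S:operator}, and set $q=2p$, so that $4<q<p^*$. Define the Banach spaces
\begin{align*}
\Omega^0&=\{u\in C^0(Z)\mid du\in\cL^q\},\\
\Omega^1&=\{\text{admissible $1$-forms }a\mid a\in\cL^q,\ da\in\cL^p\},\\
\Omega^+&=\{\text{self-dual $2$-forms in }\cL^p\}.
\end{align*}
The space $\Omega^0$ is an algebra, its elements are admissible, and the other two spaces are modules over it.

\subsection{A parametrix}
\begin{lemma}\label{L:parametrix}
There are operators $Q$ and $S$ such that
\[
\alpha=dQ\alpha+Qd\alpha+S\alpha
\]
for admissible $\alpha$ with $\alpha,d\alpha\in\cL^r$, $1<r<\infty$. The operator $S$ maps $\cL^r$ continuously into $\cE^*$. The operator $Q$ maps $\cL^r$ to admissible forms, and $dQ$ is bounded on $\cL^r$. Moreover, $Q:\cL^p\to\cL^q$ is compact, and $Q$ is bounded from $1$-forms in $\cL^q$ to $\Omega^0$.
\end{lemma}

\begin{proof}
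On $V$, let $K$ be $d^*$ composed with a parametrix for the Laplacian whose kernel is supported close to the diagonal. Near $\Lambda$, we take it to be lifted from $X$. Then $R=1-dK-Kd$ is smoothing, with uniform bounds, and it preserves admissibility by Lemma~\ref{L:stokes}(a). Let $K_U$ and $R_U$ be the analogous operators on $(U,g_U)$. Let $\chi$ be a smooth function on $V$, supported near $\Lambda$ and equal to one in a smaller neighborhood. Put
\[
J=(H+f^*K_Uf'^*)R\qquad\text{and}\qquad Q=K+\chi J.
\]
By \eqref{E:homotopy}, the stated identity holds with
\[
S=(1-\chi)R+\chi f^*R_Uf'^*R-d\chi\wedge J,
\]
and this operator takes values in $\cE^*$.

The operators $K$ and $HR$ map $\cL^r$ to $t\cL^r$ and gain one derivative locally. The operator $K_U$ maps $L^r$ to $L^r_1$, hence $L^p$ to $L^{p^*}$ and $L^q$ to H\"older continuous forms. Interior Schauder estimates on balls of radius $t/2$ turn these into the corresponding bounds in the spaces $\cL^r$, again with a local gain of one derivative. The assertions now follow from Lemma~\ref{L:stokes} and the properties of $\cL^r$ listed above.
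\end{proof}

The same bounds show that $\Omega^0\subset C^0(Z)$ is compact. For fixed $b\in\cL^q$, the map $u\mapsto ub$ from $\Omega^0$ to $\cL^q$ is compact as well, since $b$ can be approximated by forms with compact support in $V$.

\section{The anti-self-duality operator}\label{S:operator}

\subsection{Regularity}
From now on $G$ is $\Sp(1)$ or $\Sp(2)$. We will use two theorems on the smooth manifold $U$.

The first is due to Uhlenbeck \cite{U1,U2}. Consider a connection of class $L^p_{1,\rm loc}$ on a small ball, or on such a ball minus a point, whose curvature $F$ has small $L^2$ norm. Then it has a trivialization in which the connection form $b$ lies in $L^2_1$ and satisfies
\[
d^*b=0\qquad\text{and}\qquad\|b\|_{L^4}\le C\|F\|_{L^2},
\]
with $C$ independent of the radius.

The second is Gehring's lemma, in the form of \cite[Chapter V, Proposition 1.1]{Gi}. Write $\av_B$ for the average over $B$, and $cB$ for the concentric ball with $c$ times the radius. Suppose that non-negative functions $\Phi\in L^2$ and $\Psi$ satisfy
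\begin{equation}\label{E:gehring}
\av_B\Phi^2\le C\,(\av_{cB}\Phi^{4/3})^{3/2}+C\,\av_{cB}\Psi^2+\theta\,\av_{cB}\Phi^2
\end{equation}
on all small balls, where $\theta$ is small in terms of $c$. Then there is $p_0>2$ such that $\|\Phi\|_{L^r}$ is locally bounded by a multiple of $\|\Phi\|_{L^2}+\|\Psi\|_{L^r}$, for $2\le r\le p_0$.

\begin{proposition}\label{P:reg}
There are $p_0\in(2,4)$ and $\ep_0>0$ with the following property. Every neighborhood $B$ of a point $z\in\Lambda$ in $Z$ contains a neighborhood $B'$ such that:

{\rm(a)} If $F\in\cL^2$ is a closed admissible $2$-form on $B$ and $2\le r\le p_0$, then
\[
\|F\|_{r,B'}\le C\big(\|F\|_{L^2(B)}+\|F^+\|_{r,B}\big).
\]

{\rm(b)} Let $A$ be an anti-self-dual $G$-connection on $B\cap V$ with $\|F_A\|^2_{L^2}\le\ep_0$. Suppose that $f'^*A$ extends across $\Lambda-\{z\}$ as an $L^p_{1,\rm loc}$ connection. Then $A$ has an admissible connection form $a$ on $B'$ with
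\[
\|a\|_{2p_0}+\|da\|_{p_0}\le C\|F_A\|_{L^2(B)}.
\]
On compact subsets of $B'\cap V$, all derivatives of $a$ obey similar bounds.
\end{proposition}

\begin{proof}
We treat the two cases together, writing $F=F_A$ in (b) and omitting traces in (a). Decompose $U-\Lambda$ near $z$ into Whitney cubes. On each cube, let $\Phi$ be the constant equal to the supremum of $t^{-2}|F|$ over a fixed enlargement of that cube in $V$. Define $\Psi$ in the same way from the H\"older norm of $F^+$, on a larger enlargement. The energy is small in (b), so in both cases interior estimates on $V$ bound $\int\Phi^2$ over a cube by the energy of $F$ and $\int\Psi^2$ nearby. Also, $|f'^*F|\le C\Phi$ in the metric $g_U$.

We verify \eqref{E:gehring}. It is trivial for balls of radius much smaller than their distance to $\Lambda$, because $\Phi$ is constant on cubes. Any other ball lies in a ball of comparable radius $r$ centered on $\Lambda$. Let $\chi$ be a cut-off function on $U$, equal to one on a suitable multiple of that ball, with $|d\chi|\le C/r$. Up to sign and a multiple of $|F^+|^2$, the energy density is $\tr F^2$. By \eqref{E:homotopy} and Lemma~\ref{L:stokes},
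\[
\int_V(\chi\circ f)\tr F^2=\int_U\chi\,\tr(f'^*F)^2-\int_V d(\chi\circ f)\wedge H(\tr F^2).
\]
All norms below are over a fixed multiple of the ball.

For the first term on the right, use Uhlenbeck's trivialization of $f'^*A$, or a coclosed primitive of $f'^*F$ in case (a). Integrating the Chern--Simons form by parts bounds this term by
\[
Cr^{-1}\|\Phi\|_{L^2}\|\Phi\|_{L^{4/3}}+C\|\Phi\|_{L^2}^3.
\]
The cubic term occurs only in (b), where it is at most $C\ep_0^{1/2}\|\Phi\|^2_{L^2}$.

The second term is at most $Cr^{-1}\int t\,\Phi^2$. The region $t\le\theta r$ contributes at most $C\theta\|\Phi\|^2_{L^2}$. On the remaining region, $\Phi\le C(\theta r)^{-3}\|\Phi\|_{L^{4/3}}$.

Altogether, the two terms are bounded by
\[
C(\theta+\ep_0^{1/2})\|\Phi\|_{L^2}^2+C_\theta\, r^{-2}\|\Phi\|^2_{L^{4/3}}.
\]
For small $\theta$ and $\ep_0$ this gives \eqref{E:gehring}. Gehring's lemma and interior estimates now prove (a), and in case (b) they bound $\|\Phi\|_{L^{p_0}}$.

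To finish (b), let $b$ be Uhlenbeck's connection form for $f'^*A$ on a ball about $z$. It is small in $L^4$, so elliptic regularity bounds it in $L^{p_0}_1$ on a smaller ball. Interior estimates on Whitney cubes then bound $b$ in $\cL^{2p_0}$ and $db$ in $\cL^{p_0}$. Parallel transport along the homotopy from $f'f$ to the identity turns the trivialization of $f^*f'^*A$ into a trivialization of $A$, in which
\[
a=f^*b+\vartheta.
\]
Here $\vartheta$ is the integral of the curvature along the homotopy, so $\vartheta\in t\cL^{p_0}$ and $d\vartheta\in\cL^{p_0}$. By Lemma~\ref{L:stokes}, the form $a$ is admissible.
\end{proof}

We now fix $p$ with $2<p<p_0$.

\subsection{Hodge theory}
Let $\cH^+\subset\Omega^+$ be the space of closed admissible self-dual forms, and write $b^+=b^+(Z)$.

\begin{proposition}\label{P:hodge}
For $a\in\Omega^1$ we have $\|da\|_p\le C\|d^+a\|_p$. The kernel of $d^+$ is $d\Omega^0$. Furthermore, $\Omega^+=d^+\Omega^1\oplus\cH^+$ and $\dim\cH^+=b^+$.
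\end{proposition}

\begin{proof}
Lemma~\ref{L:stokes} gives $\|da\|^2_{L^2}=2\|d^+a\|^2_{L^2}$, so the estimate follows from Proposition~\ref{P:reg}(a). If $da=0$ then $a=dQa+Sa$, and $Sa$ is exact because $H^1(Z;\R)=0$.

Next, let $\omega$ be an $L^2$ form with $\omega^+\in\cL^p$, such that $\int\omega\wedge da=0$ for all $a\in\Omega^1$. Then $\omega$ is closed on $V$, and it lies in $\cL^2$ by interior estimates. For a test form $\beta$ on $U$,
\[
\int_U f'^*\omega\wedge d\beta=\int_V(\omega-dH\omega)\wedge df^*\beta=0.
\]
Thus $\omega$ is admissible, and it lies in $\cL^p$ by Proposition~\ref{P:reg}(a).

Let $\mathcal B$ be the $L^2$ closure of $d\Omega^1$. Its projection to the self-dual forms has closed range. By the previous paragraph, the orthogonal complement of that range is $\cH^+$. So any element of $\Omega^+$ is $\omega^++\eta$, with $\eta\in\cH^+$ and with $\omega\in\mathcal B\cap\cL^p$ admissible. In the formula $\omega=dQ\omega+S\omega$, the form $S\omega$ pairs trivially with all closed forms in $\cE^2$, so it is exact. Hence $\omega\in d\Omega^1$.

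It follows that every class in $H^2(Z;\R)$ is the sum of a closed self-dual form and a closed anti-self-dual form. This gives $\dim\cH^+=b^+$.
\end{proof}

\subsection{The index}
Every vector bundle $W$ over $Z$ is the image of a projection valued function $\Pi$ with entries in $\Omega^0$. A connection on $W$ will mean $d_A=\Pi d+b$ with $b\in\Omega^1(\operatorname{End}W)$. A \emph{gauge operator} is a bounded operator $\delta$, from $W$-valued $1$-forms in $\cL^q$ to $\Omega^0(W)$, such that $\delta d_A-1$ is compact. This condition does not depend on $A$. The gauge operators form a convex set, which contains $\Pi Q$.

\begin{proposition}\label{P:index}
The operator
\[
D=\delta\oplus d_A^+:\Omega^1(W)\longrightarrow\Omega^0(W)\oplus\Omega^+(W)
\]
is Fredholm. For a finite complex $N$, it defines natural homomorphisms $\Ind:KO(N\times Z)\to KO(N)$ and $\Ind:K(N\times Z)\to K(N)$. The latter satisfies
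\begin{equation}\label{E:index}
\ch(\Ind W)=-\ch(W)\,\big/\,\big(2[Z]+(1+b^+)[{\rm pt}]\big).
\end{equation}
\end{proposition}

\begin{proof}
Suppose that $a_n$ is bounded and $Da_n$ converges. By Lemma~\ref{L:parametrix}, $a_n=d_Au_n+b_n$, where $u_n=\Pi Qa_n$ is bounded and $b_n$ is precompact in $\cL^q$. Applying $\delta$ shows that $u_n$ is precompact in $\Omega^0$. Thus a subsequence of $a_n$ converges in $\cL^q$. Then $d^+a_n$ converges in $\cL^p$, and so does $da_n$ by Proposition~\ref{P:hodge}. Hence $D$ has closed range and finite dimensional kernel.

The index of such operators is constant along paths. The sum of the operators for $W$ and a complementary bundle is homotopic to copies of the untwisted operator, which has index $-(1+b^+)$ by Proposition~\ref{P:hodge}. So $D$ is Fredholm. Since all choices are convex, $\Ind$ is well defined.

The complex index is $K(N)$-linear. By the K\"unneth theorem, it suffices to prove \eqref{E:index} when $N$ is a point. The index is then a linear function of the rank, $c_1$ and $\ch_2$. It is unchanged by complex conjugation, so $c_1$ does not appear.

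To find the coefficient of $\ch_2$, take $W$ to be trivial outside a ball in $V$, and transplant the ball and the bundle to $S^4$. On a shell inside the ball, use a rotation matrix whose angle goes from $0$ to $\pi/2$. It identifies forms on $(Z,W)\sqcup(S^4,\C^m)$ with forms on $(Z,\C^m)\sqcup(S^4,W)$. It preserves gauge operators, and it changes $d_A$ by a term of order zero. The argument of the first paragraph applies along the linear path between the resulting operators. So the coefficient is the same as on $S^4$, where it is $-2$.
\end{proof}

\section{Instanton moduli spaces}\label{S:moduli}

\subsection{Definition}
Let $E$ be a quaternionic bundle over $Z$ with structure group $G$ and charge $k=c_2(E)$. Gauge transformations of class $\Omega^0$ act smoothly on its connections. Fix a base point in $V$.

The quotient by the based gauge group is a Banach manifold with an action of $G$; we call its points \emph{framed} connections. Indeed, the existence of $\delta$ shows that the image of $d_A$ has a closed complement. The action is proper because of the equation $du=ua-a'u$ and the compactness of $\Omega^0\subset C^0(Z)$.

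Lemma~\ref{L:stokes} gives the Chern--Weil formula
\begin{equation}\label{E:energy}
\|F_A^-\|_{L^2}^2-\|F_A^+\|^2_{L^2}=8\pi^2k.
\end{equation}

Choose the metric on $V$ to be flat near a point $z_0$. For small $\rho>0$, let $Z_\rho=Z\,\#\,\overline{\C P}{}^2$ be obtained by replacing the ball of radius $\rho$ about $z_0$ with a fixed punctured $\overline{\C P}{}^2$, scaled by $\rho$. Call the inserted piece $P$ and the exceptional class $e$. Let $\kappa:Z_\rho\to Z$ collapse $P$ and be the identity beyond radius $2\rho$. Put $Z_0=Z$. All of the preceding results apply to each $Z_\rho$. The extra summand will supply a reducible solution, from which we will compute a degree.

Choose disjoint closed balls $D_1,\dots,D_{b^+}$ in $V-\{z_0\}$. Choose smooth self-dual forms $\omega_j$, supported in the interior of $D_j$, that pair non-degenerately with $\cH^+(Z)$. Let $3\gamma>0$ be smaller than the first positive Neumann eigenvalue of every $D_j$. We consider connections $A$ that satisfy the following condition for every $j$:
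\begin{equation}\label{E:gap}
\begin{gathered}
\text{the Neumann operator $d_A^*d_A$ on $\ad E|_{D_j}$ has exactly $\dim G$}\\
\text{eigenvalues in $[0,\gamma]$, and none in $(\gamma,2\gamma)$.}
\end{gathered}
\end{equation}
Let $\fg_j(A)$ be the sum of these low eigenspaces. It is a smooth vector bundle on a neighborhood of the set \eqref{E:gap}. A \emph{solution} on $Z_\rho$ is a pair $(A,\xi)$, with $A$ satisfying \eqref{E:gap} and $\xi_j\in\fg_j(A)$, such that
\begin{equation}\label{E:asd}
F_A^+=\sum_j\xi_j\,\omega_j.
\end{equation}
We write $|\xi|$ for the $L^2$ norm. Near $\Lambda$ and $P$, this is the ordinary anti-self-duality equation.

Eigensections gain a derivative, so the right hand side of \eqref{E:asd} has compact derivative. By Proposition~\ref{P:index}, the equation is therefore Fredholm modulo gauge, with index bundle
\begin{equation}\label{E:tangent}
\Ind(\ad E)+\textstyle\sum_j\fg_j.
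\end{equation}
In the framed problem, one adds the fiber of $\ad E$ at the base point.

\subsection{Compactness}
\begin{proposition}\label{P:compact}
Let $\rho_n$ be constant or tend to zero, with limit $\rho$. Let $(A_n,\xi_n)$ be solutions of fixed charge on $Z_{\rho_n}$ with $|\xi_n|$ bounded. Then a subsequence converges up to gauge, in $\Omega^1$ locally away from a finite set, to a solution $(A,\xi)$ on $Z_\rho$. Moreover,
\[
|F_{A_n}|^2\longrightarrow|F_A|^2+8\pi^2\sum_z m_z\delta_z
\]
as measures, where the $m_z$ are non-negative integers. If $\rho_n$ is constant and all $m_z$ vanish, the convergence is global.
\end{proposition}

\begin{proof}
The energy is bounded by \eqref{E:energy}. Pass to a weak limit of the energy densities, and remove the finitely many points whose mass exceeds the threshold for the local gauge theorems. If $\rho_n\to0$, remove $z_0$ as well.

On $V$, Kato's inequality bounds $\xi_n$ in $L^\infty$. Uhlenbeck's compactness and removable singularity theorems therefore apply there. The low eigenvalues and eigenspaces converge, because the eigensections are uniformly bounded and points have zero capacity. So \eqref{E:gap} and \eqref{E:asd} pass to the limit.

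Near a point of $\Lambda$, the connection $f'^*A_n$ has its connection form in $L^q$ and its curvature in $L^p$. It is thus of class $L^p_1$ in local Coulomb gauges, and Proposition~\ref{P:reg}(b) applies. The new trivialization differs from the old one by an element of $\Omega^0$. Indeed, it is continuous at $\Lambda$, because the holonomy along the homotopy is $1+O(t^{1-4/q})$; and its derivative lies in $\cL^q$ by the equation $du=ua-a'u$.

Since $p<p_0$, the new connection forms are precompact in $\Omega^1$. The transition functions are then precompact in $\Omega^0$, and they can be patched as in \cite[Section 4.4.2]{DK}. At a removed point of $\Lambda$, Proposition~\ref{P:reg}(b) extends the limit across that point.

Finally, splice $A_n$ on a small neighborhood of $z$ with $A$ outside it. By \eqref{E:energy}, the charge of the result exceeds that of $A$ by $m_z+o(1)$. So $m_z$ is an integer.
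\end{proof}

\subsection{Solutions of charge zero}
\begin{lemma}\label{L:zero}
There is $\beta>0$ such that, for $0\le\rho\le\beta$, every solution of charge zero on $Z_\rho$ with $|\xi|\le\beta$ is trivial.
\end{lemma}

\begin{proof}
If $\xi=0$ then the connection is flat, hence trivial. Suppose then that there are solutions with $\rho_n\to0$ and $0\ne|\xi_n|\to0$. By \eqref{E:energy}, $\|F_{A_n}\|_{L^2}\le C|\xi_n|$.

Fix a small $r$. For $\eta$ in a basis of $\cH^+(Z)$, subtract an exact form supported near $z_0$. This gives a closed form $\eta'$ that vanishes within distance $r$ of $z_0$, with $\|\eta-\eta'\|_{L^2}\le Cr^2$.

Cut $A_n$ off on the shell between radii $r/2$ and $r$, using a trivialization there in which it is $O(|\xi_n|)$. We obtain connections on $Z$ that converge to the trivial one. By Proposition~\ref{P:reg}, their curvatures are $O(|\xi_n|)$ in $\cL^p$. Put them in a slice through the trivial connection. Proposition~\ref{P:hodge} then bounds the connection forms by $\|a_n\|_q\le C_r|\xi_n|$. In this gauge,
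\[
\int F_{A_n}\wedge\eta'=\int a_n\wedge a_n\wedge\eta'=O(|\xi_n|^2).
\]
Since $\eta$ is self-dual, it follows that
\[
\Big|\int F_{A_n}^+\wedge\eta\,\Big|\le C_r|\xi_n|^2+Cr^2|\xi_n|.
\]
But $\xi_n/|\xi_n|$ subconverges to a non-zero collection of constant sections, and the $\omega_j$ pair non-degenerately with $\cH^+$. For small $r$, this contradicts \eqref{E:asd}.
\end{proof}

We also take $\beta$ so small that $|\xi|\le\beta$ implies $\|F_A^+\|_{L^2}^2<8\pi^2$. Such solutions have non-negative charge.

\section{The link of the concentrated instantons}\label{S:link}

Assume now that $Z$ is spin. After adding copies of $S^2\times S^2$ to $V$, we may also assume that $b^+$ is even and positive.

\subsection{Definition}
Fix a distance function $d$ on $Z$. For a connection on $Z_\rho$, set
\[
s(A)=\iint d(\kappa x,\kappa y)\,|F_A(x)|^2\,|F_A(y)|^2.
\]
This is a smooth gauge invariant function. Let $\M_G$ be the space of framed solutions of charge one on $Z_\rho$ with $|\xi|\le\beta$ and $s\le\ep$. The \emph{link} $L_G\subset\M_G$ is the subset where $s=\ep$.

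\begin{lemma}\label{L:link}
{\rm(a)} As $\ep,\rho\to0$, any sequence in $\M_G$ subconverges to the trivial solution, with its energy concentrating at a single point.

{\rm(b)} For fixed $\ep$, a sequence in $L_G$ with $\rho$ fixed or tending to zero has all $m_z=0$.
\end{lemma}

\begin{proof}
In (a), the limiting measure has $s=0$. It is therefore a point mass, and the limiting connection is flat. In (b), if some $m_z$ were positive, the limit would have charge zero. It would be trivial by Lemma~\ref{L:zero}, and the measure would be a point mass. This contradicts $s=\ep$.
\end{proof}

We choose $\ep$ small, and then $\rho>0$ small in terms of $\ep$. Lemma~\ref{L:link} has the following consequences.
\begin{enumerate}
\item The conditions \eqref{E:gap} and $|\xi|\le\beta$ hold with room to spare on $\M_G$, and $L_G$ is compact.
\item Each $A\in\M_G$ has a center $\pi(A)\in Z$. To define it, embed $Z$ as a neighborhood retract in Euclidean space and retract the barycenter of the energy.
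\item Let $B$ be the ball about $\pi(A)$ of some radius $r$, which we may prescribe in advance. Off $\kappa^{-1}(B)$, the connection $A$ has trivializations with small connection form. Any two of them differ by a map that is uniformly close to a constant. Along the neck at $z_0$, this uses the exponential decay estimate of \cite[Proposition 7.3.3]{DK}.
\item A connection in $L_G$ has small energy near $P$. It therefore has trivializations with the same properties over $P$.
\end{enumerate}

No connection in $L_G$ commutes with a complex structure in $\operatorname{End}_{\mathbb H}E$. Otherwise we would have $E=W\oplus\overline W$ and $1=2c_2(W)-c_1(W)^2$. But $c_1(W)\cdot e=0$ by (4), and the intersection form of $Z$ is even. In particular, $SO(3)$ acts freely on $L_{\Sp(1)}$.

The bundle \eqref{E:tangent} is orientable near $\M_G$. To see this, note that a $G$-bundle on a complex of dimension less than $8$ is pulled back from $S^4$. Comparing $p_1$ there gives
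\begin{equation}\label{E:KO}
\ad E=(n+1)E_\R\qquad\text{in reduced $KO$-theory, for }G=\Sp(n).
\end{equation}
Apply this to a loop of connections, and note that $\Ind E_\R$ has a complex structure. The bundle $\fg_j$ is oriented by evaluation at a point of $D_j$ away from the center.

We will use finite dimensional models near compact invariant sets of solutions. Choose finitely many smooth sections of the target bundle that span the cokernels. By compactness, the cut-off functions needed here can be taken to depend on finitely many linear coordinates in a chart. By the Peter--Weyl theorem, we may approximate the sections so that they lie in a finite dimensional $G$-invariant space $O$. Solving \eqref{E:asd} modulo $O$ gives a finite dimensional $G$-manifold with an equivariant map to $O$. The zeros of this map are the original solutions.

For $G=\Sp(1)$, divide such a model for the link by $SO(3)$ and make a small generic perturbation. The result is a closed orientable smooth $4$-manifold $N$ with a map $\pi:N\to Z$. Let $\bV$ be the universal $SO(3)$ bundle on $N\times Z_\rho$. Stably,
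\begin{equation}\label{E:TN}
TN=\Ind\bV+\textstyle\sum_j\fg_j.
\end{equation}

\subsection{Characteristic classes}
Define rational classes
\[
c=-\tfrac14p_1(\bV),\qquad u=c/[{\rm pt}],\qquad\mu=c/e,\qquad v=-\tfrac14p_1(\fg_1).
\]
Let $\Delta\in H^4(Z\times Z)$ be dual to the diagonal.

\begin{lemma}\label{L:class}
On $N$, the bundles $\fg_j$ are all isomorphic, and $\bV|_{N\times P}$ is pulled back from $N$. Moreover,
\[
c=v+(\pi\times\kappa)^*\Delta.
\]
\end{lemma}

\begin{proof}
Choose the trivializations in (3) continuously over the members of a finite open cover of $N$. Let $\gamma_{ab}(A,z)$ be the transition functions, and let $\phi_a$ be a partition of unity. Away from the graph of $\pi$, the bundle $\bV$ is the image of the projection $(\sqrt{\phi_a\phi_b}\,\gamma_{ab})$.

The same trivializations give frames of $\fg_j$: extend by zero, project to the low eigenspace, and orthonormalize. The transition functions of these frames are close to $\gamma_{ab}(A,z)$ for every $z$. The corresponding projections are therefore close. So the $\fg_j$ are isomorphic to one another, and to $\bV$ on the set where $d(\kappa z,\pi A)>r$. The statement about $P$ follows from (4) in the same way.

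In particular $\mu=0$, so $c=(1\times\kappa)^*\bar c$ for a class $\bar c$ on $N\times Z$. A proper map of degree one is injective on cohomology, so $\bar c-v$ vanishes outside the $r$-neighborhood of the graph of $\pi$. For small $r$, that neighborhood deforms into the graph within $N\times Z$. By Poincar\'e duality, $\bar c-v$ is a multiple of $(\pi\times1)^*\Delta$ over each component of $N$. The multiple is the charge, which is one.
\end{proof}

\begin{lemma}\label{L:spin}
The bundle $\bV$ lifts to an $\Sp(1)$ bundle $\bE$, and $N$ is spin.
\end{lemma}

\begin{proof}
The first statement is analogous to a result of \cite{AMR}. Let $\Sigma\to N$ be a map of a closed surface, possibly non-orientable. Over $\Sigma\times Z_\rho$, the bundle $\bV$ lifts to a $U(2)$ bundle with $c_1$ pulled back from $\Sigma$. The second Wu class of $\Sigma\times Z_\rho$ is dual to $e$. So, modulo $2$,
\[
\langle c_1,\Sigma\rangle=\langle c_1c_2,\Sigma\times Z_\rho\rangle=\langle Sq^2c_2,\Sigma\times Z_\rho\rangle=\langle c_2,\Sigma\times e\rangle.
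\]
The last number is zero by Lemma~\ref{L:class}. Hence $w_2(\bV)=0$.

By \eqref{E:KO}, the restriction of $\Ind\bV$ to $\Sigma$ is stably twice an oriented bundle. So is $\sum\fg_j$, because $b^+$ is even. By \eqref{E:TN}, $w_2(N)$ vanishes on $\Sigma$.
\end{proof}

\subsection{The reducible}
\begin{proposition}\label{P:degree}
The map $\pi:N\to Z$ has odd degree.
\end{proposition}

\begin{proof}
We first show that $\M_{\Sp(1)}$ contains exactly one reducible orbit. A reducible is given by a line bundle with $c_1^2=-1$. By (3), $c_1$ vanishes on $H_2(Z)$, so $c_1=\pm e$.

For such a connection, \eqref{E:asd} is linear. It asks for a closed form $F$ in the class $2\pi e$ with $F^+=\sum\xi_j\omega_j$, where the $\xi_j$ are constants. By Lemma~\ref{L:zero}, the homogeneous problem has only the zero solution. So by Proposition~\ref{P:hodge} there is exactly one $F$.

Pairing with the forms $\eta'$ of Lemma~\ref{L:zero} gives $|\xi|\le Cr^2\|F\|_{L^2}$ whenever $2\rho<r$. Together with \eqref{E:energy}, this shows that $\xi\to0$ as $\rho\to0$. By Proposition~\ref{P:reg}(a), $F$ then subconverges in $L^2$ away from $z_0$. The limit is an exact anti-self-dual form on $Z$, hence zero. Thus $s\to0$, and for small $\rho$ the reducible lies in the interior of $\M_{\Sp(1)}$.

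By Proposition~\ref{P:compact} and Lemma~\ref{L:zero}, a divergent sequence in $\M_{\Sp(1)}$ subconverges to the trivial solution, concentrating at one point of $Z_\rho$. Define $s'$ like $s$, but with a distance function on $Z_\rho$. For small $\ep'$, the part of $\M_{\Sp(1)}$ where $s'\ge\ep'$ is compact, and it contains the link and the reducible.

Take a finite dimensional model of this part, divide by $SO(3)$, and perturb. By \eqref{E:index}, the complex index normal to the reducible is $3$. As in \cite{Do}, we can therefore arrange that a neighborhood of the reducible is a cone on $\C P^2$. Removing the cone leaves a compact oriented $5$-manifold with boundary
\[
N\sqcup N'\sqcup\C P^2,
\]
where $N'$ is the level $s'=\ep'$.

The class $\alpha=u-v+\mu^2$ is defined on this $5$-manifold. We evaluate it on the three parts of the boundary.
\begin{itemize}
\item On $N$, Lemma~\ref{L:class} gives $\langle\alpha,N\rangle=\deg\pi$.
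\item On $N'$ there is a center map $\pi'$ to $Z_\rho$. The proof of Lemma~\ref{L:class}, with $Z_\rho$ in place of $Z$, shows that $c-v$ is dual to the graph of $\pi'$. So $\langle\alpha,N'\rangle=(1+e\cdot e)\deg\pi'=0$.
\item On $\C P^2$ we have $c=-\frac14(x+2e)^2$, where $x$ generates $H^2(\C P^2;\Z)$. So $u=v$ and $\mu=x$, and $\alpha$ evaluates to $\pm1$.
\end{itemize}
Hence $\deg\pi=\pm1$ for the boundary orientation, and $\deg\pi$ is odd for any orientation of $N$.
\end{proof}

\subsection{A relation from $\Sp(2)$}
Let $E_j\to N$ be the bundle of low Neumann eigenspaces of $\bE$ on $D_j$. The proof of Lemma~\ref{L:class} shows that $\ad E_j\cong\fg_1$, so $c_2(E_j)=v$. Set
\[
I=\Ind\bE+\textstyle\sum_jE_j\in K(N).
\]
By \eqref{E:index}, this class has rank zero, and $c_1(I)=0$ rationally.

\begin{proposition}\label{P:sp2}
For a suitable orientation of $N$, we have $\langle c_2(I),N\rangle=0$.
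\end{proposition}

\begin{proof}
By \eqref{E:index}, the link $L=L_{\Sp(2)}$ has virtual dimension $11$. Let $T\subset\Sp(2)$ be the diagonal torus, with weights $x_1$ and $x_2$. Let $T_0\subset T$ be the circle of scalar matrices, and put $y=x_2-x_1$.

No connection in $L$ commutes with a complex structure, so $T_0$ acts with finite stabilizers. Dividing a finite dimensional model by $T_0$ gives an oriented orbifold with an action of $T/T_0$. It carries a compactly supported equivariant Euler class, which represents $L/T_0$. The virtual dimension of $L/T_0$ is $10$, so
\[
\int_{L/T_0}(x_1+x_2)=0.
\]
We evaluate this integral by the localization formula \cite{AB}.

Suppose that a circle in $T$ fixes a point of $L$. One of its weights must be zero, since otherwise it would define a complex structure. The connection then splits into two $\Sp(1)$ solutions, of charges one and zero. The second is trivial by Lemma~\ref{L:zero}. So the fixed set consists of two copies of $L_{\Sp(1)}/U(1)$, one for each factor.

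The first copy is represented by the projectivization of $\bE|_{N\times{\rm pt}}$. On it, $x_1^2=-u$, and $x_1$ integrates to one on the fiber. Along this copy,
\[
\ad(E\oplus\mathbb H)=\ad E\oplus E\oplus\R^3.
\]
The last summand contributes zero to the framed index bundle. The virtual normal bundle comes from the summand $E$. It is $I+\bE|_{N\times{\rm pt}}$ with weight $x_2$, and its Euler class is
\[
x_2^2+w,\qquad\text{where }w=c_2(I)+u.
\]
The orientation of $L$ and the complex structure of the normal bundle determine an orientation of $N$. With it, the first copy contributes
\[
\int(2x_1+y)\left(\frac1{(x_1+y)^2}-\frac{w}{(x_1+y)^4}\right)=\frac1{y^4}\int\big(2x_1^3+2wx_1\big)=\frac{2\,\langle c_2(I),N\rangle}{y^4}.
\]

The matrix interchanging the two factors lies in the connected centralizer of $T_0$, so it preserves the orientation of $L/T_0$. It fixes $x_1+x_2$ and reverses the sign of $y$. The second copy therefore makes the same contribution. Their sum is zero, and the result follows.
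\end{proof}

\subsection{Proof of Theorem~\ref{T:C}}
Orient $N$ as in Proposition~\ref{P:sp2}. Write $n=\deg\pi$, $\chi=\chi(Z)$ and $\sigma=\sign(Z)$, so that $1+b^+=(\chi+\sigma)/2$. We identify classes in $H^4(N;\Q)$ with their values on $N$. Lemma~\ref{L:class} gives
\[
c/[{\rm pt}]=v+n\qquad\text{and}\qquad c^2/[Z_\rho]=2v+n\chi.
\]
Also,
\[
\ch(\bE)=2-c+\tfrac1{12}c^2\qquad\text{and}\qquad\ch(\bV\otimes\C)=3-4c+\tfrac43c^2.
\]
Since $b^+(Z_\rho)=b^+$, formulas \eqref{E:index} and \eqref{E:TN} yield
\begin{align*}
\ch_2(I)&=-\tfrac16(2v+n\chi)+(1+b^+)(v+n)-b^+v=\tfrac23v+n\big(\tfrac13\chi+\tfrac12\sigma\big),\\
p_1(N)&=-\tfrac83(2v+n\chi)+4(1+b^+)(v+n)-4b^+v=-\tfrac43v+n\big(2\sigma-\tfrac23\chi\big).
\end{align*}
Therefore
\[
p_1(N)+2\ch_2(I)=3n\sigma.
\]
By Proposition~\ref{P:sp2}, $\ch_2(I)=0$, so $\sign(N)=n\,\sign(Z)$. The manifold $N$ is smooth, and it is spin by Lemma~\ref{L:spin}. Its signature is thus divisible by $16$, by Rohlin's theorem. Since $n$ is odd by Proposition~\ref{P:degree}, the same holds for $\sign(Z)$.\qed

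\section{Relation with the Casson--Sullivan invariant}\label{S:cs}

Let $W$ be a closed oriented hyperbolic manifold of dimension $k$, with $1\le k\le4$. When $k=1$, we take $W$ to be a circle and regard a point as an almost convex hypersurface.

\begin{theorem}\label{T:general}
Let $M=W\times S^{4-k}$, and let $h:X\to M$ be a homeomorphism from a smooth manifold. Then $\cs(h)$ vanishes on $[Y\times S^{4-k}]$ for every almost convex hypersurface $Y$ in $W$.
\end{theorem}

\begin{proof}
We may assume that $Y$ is connected. Let $\mathrm{II}$ be its shape operator. The normal exponential map $Y\times[0,\infty)\to W$ pulls the hyperbolic metric back to
\[
d\tau^2+\big|(\cosh\tau+\sinh\tau\;\mathrm{II})\,\cdot\,\big|^2.
\]
It is a local diffeomorphism because $\mathrm{II}>-1$. Take the product with the unit sphere $S^{4-k}$, put $t=e^{-\tau}$, and multiply the metric by $t^2$. The result is
\[
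g_U=dt^2+t^2g_{S^{4-k}}+\tfrac14\big|\big(1+\mathrm{II}+t^2(1-\mathrm{II})\big)\,\cdot\,\big|^2.
\]
This is a smooth metric on $U=Y\times D^{5-k}$, in which $t$ is the distance to $\Lambda=Y\times\{0\}$. We have thus constructed a conformal end $\varpi:U-\Lambda\to M$.

Give $U-\Lambda$ the smooth structure pulled back from $X$. Choose a compact connected neighborhood of $\Lambda$ whose boundary is smooth in this structure. Since $U$ is spin, we can cap off each boundary component with a smooth spin manifold. Either $\Lambda$ separates the result, or it has codimension at least two. So the fundamental group is generated by conjugates of loops that miss $\Lambda$. Spin surgeries on these loops produce a simply connected spin manifold $Z$ modeled on $h$.

The Kirby--Siebenmann class of $Z$ relative to $V$ lies in $H^4(U,U-\Lambda;\Z/2)$. It is the coboundary of the difference class $\varpi^*\cs(h)$ between the two smoothings of $U-\Lambda$. Hence
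\[
\langle\cs(h),[Y\times S^{4-k}]\rangle=\ks(Z).
\]
For closed topological spin $4$-manifolds, $\ks(Z)=\sign(Z)/8\pmod 2$; see \cite[Section 10.2B]{FQ}. This is zero by Theorem~\ref{T:C}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:A}]
Take $k=4$. Then $M\times S^0$ consists of two copies of $M$. Apply Theorem~\ref{T:general} to the homeomorphism that is $h$ over one copy and the identity over the other.
\end{proof}

\section{Examples}\label{S:examples}

\subsection{Right-angled polytopes}
We prove Theorem~\ref{T:B}. The group $(\Z/2)^m$ acts on $M_\cP$ by reflections, with fundamental chamber $\cP$. For a set $J$ of facets, let $\cP_J\subset\partial\cP$ be their union. Davis' theorem \cite{Da} states that
\[
H_3(M_\cP;\Z/2)\cong\bigoplus_J H_3(\cP,\cP_J;\Z/2).
\]
Here a relative cycle corresponds to the sum of its translates under $(\Z/2)^J$.

The summand is zero when $J$ is empty or contains all the facets. For other $J$, it is generated by the components of the closure of $\partial\cP-\cP_J$. The corresponding cycles are unions of boundary components of the submanifold
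\[
M_J=(\Z/2)^J\cdot\cP\subset M_\cP.
\]

This submanifold is locally an intersection of half-spaces, so it is locally convex. Pushing a boundary component slightly outward and smoothing it gives an almost convex hypersurface. Such hypersurfaces therefore generate $H_3(M_\cP;\Z/2)$, and Theorem~\ref{T:A} gives $\cs(h)=0$.

The smooth structures on the two ends of $M_\cP\times[0,1]$ then extend over the interior \cite{KS,FQ}. The result is the required smooth $s$-cobordism.\qed

\subsection{Totally geodesic hypersurfaces}
Suppose that a closed oriented hyperbolic $4$-manifold $M$ contains $n$ closed oriented totally geodesic hypersurfaces that are independent in $H_3(M;\Z/2)$. By Theorem~\ref{T:A}, at most a fraction $2^{-n}$ of the concordance classes of smoothings of $M\times\R$ contain a product. In particular, let $\gamma$ be a loop that crosses one of these hypersurfaces an odd number of times. Then the class dual to $\gamma$ is not realized by any smooth structure on $M$.

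\subsection{Products with spheres}
For $k=1$ or $2$, the classes in Theorem~\ref{T:general} generate $H_3(M;\Z/2)$, since we may take $Y$ to be a point or a closed geodesic.

\begin{corollary}
Let $M$ be $S^1\times S^3$, or the product of $S^2$ with a closed oriented surface of genus at least two. Then every homeomorphism from a smooth manifold to $M$ has vanishing Casson--Sullivan invariant.
\end{corollary}

A smooth homotopy $S^1\times S^3$ is homeomorphic to $S^1\times S^3$ by \cite{FQ}. Its Rohlin invariant is therefore zero, and its invariant $\lambda_{\rm SW}$ is even.

\end{document}
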